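\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hilbert}{\mathbb{H}}
\newcommand{\grad}{\overline{\nabla}}
\newcommand{\lap}{\overline{\Delta}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}

\title[The 3D QG System with H\"older Surface Temperature]{Well-Posedness for the 3D Quasi-Geostrophic System on a Bounded Domain with H\"older Continuous Surface Temperature}
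\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study inviscid quasi-geostrophic flow in a cylinder, with the lateral boundary conditions of Novack and Vasseur and with potential vorticity vanishing near the top and bottom. We prove local existence, uniqueness, and stability for surface temperatures which are only $C^\gamma$, for any $\gamma>0$, provided they are monotone across a family of smooth isotherms. We also prove that smooth monotone fronts of thickness $\delta$ persist for a time independent of $\delta$, and that every smooth sharp front is a limit of classical solutions for as long as it exists. The results hold for 2D SQG as well.
\end{abstract}
\maketitle

\section{Introduction}
Slow motions of a rotating, stratified fluid are commonly modeled by the quasi-geostrophic system. Consider a cylinder $\Omega\times[0,h]$ with lids $\Sigma=\Omega\times\{0,h\}$. In this setting Novack and Vasseur \cite{nv18} derived the equations
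\[
\begin{dcases}
(\partial_t+u\cdot\grad)\,q=0,\qquad q=\cL(\Psi)+\beta_0x_2 & \Omega\times(0,h)\\
(\partial_t+u\cdot\grad)\,g=0,\qquad g=\partial_\nu\Psi & \Sigma\\
\Psi(x,z,t)=\Psi(z,t) & \partial\Omega\times[0,h]\\
\int_{\partial\Omega\times\{z\}}\grad\Psi\cdot\nu_s=j(z) & [0,h].
\end{dcases}\qquad (QG)
\]
Here $\grad$ is the gradient in $x=(x_1,x_2)$, the velocity is $u=\grad^\perp\Psi$, and $\cL=\lap+\partial_z(\lambda(z)\partial_z)$. We call $q$ the potential vorticity and $g$ the surface temperature.

In \cite{nv19}, the same authors built classical solutions for a time comparable to the inverse of the $H^4$ norm of the data. Such a bound says nothing about temperature fronts, where $\grad g$ is very large or infinite. On the lids $u$ is a singular integral of $g$, so the usual methods need $g$ to be better than Lipschitz. We show that one can do without any bound on $\grad g$ when the temperature is monotone across smooth isotherms.

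Throughout, $\Omega$ is smooth, bounded, and simply connected, $\lambda>0$ and $j$ are smooth on $[0,h]$, and $\beta_0\in\R$. The initial potential vorticity $q_0$ is smooth and supported in a slab $\cM=\overline\Omega\times[z_0,h-z_0]$ with $z_0>0$. The notions of solution are defined in Section \ref{definitions}.

\begin{theorem}\label{rough}
Let $g_0=P(\Phi_0)$, where
\begin{enumerate}
\item $\Phi_0\in C_c^\infty(\Sigma)$,
\item $P$ is nondecreasing, $P(0)=0$, and $P\in C^\gamma$ for some $\gamma\in(0,1]$,
\item $P$ is $C^\infty$ on the closure of a neighborhood $\mathcal V$ of the critical values of $\Phi_0$.
\end{enumerate}
There is a time $T_0>0$, which depends on $P$ only through $\gamma$, $\|P\|_{C^\gamma}$, $\mathcal V$, and finitely many derivatives of $P$ on $\mathcal V$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item (QG) has a renormalized solution on $[0,T_0]$ with $g=P(\Phi)\in L^\infty_tC^\gamma_x$. The function $\Phi$ is Lipschitz, its level sets at regular values of $\Phi_0$ are $C^\infty$ curves, and $q(t)$ is smooth.
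\item This is the only bounded renormalized solution with these data. If $(\tilde q,\tilde g)$ is any bounded renormalized solution with $\tilde q_0$ supported in $\cM$, then for almost every $t\le T_0$
\[
\|\tilde g-g\|_{L^1}^2+\|\tilde q-q\|_{L^2}^2\le C\left(\|\tilde g_0-g_0\|_{L^1}+\|\tilde q_0-q_0\|_{L^2}^2\right)^{e^{-Ct}},
\]
where $C$ depends on $(\tilde q,\tilde g)$ only through its $L^\infty$ norm.
\item If $P$ is smooth, the solution is classical on all of $[0,T_0]$.
\end{enumerate}
\end{theorem}

The choice $P(a)=a$ gives every smooth, compactly supported temperature. At the other extreme, $P$ may contain a Cantor function, and then the velocity on the lids is in general only H\"older continuous.

The same estimates are uniform as a front becomes thin. A \emph{smooth sharp front} is a solution $(q^\sharp,g^\sharp)$ in which $g^\sharp$ is piecewise constant and jumps across finitely many smooth closed curves. Such solutions exist locally in time by Proposition \ref{sharpexists}. Near each curve we use coordinates $(s,r)$, where $s\in\T=\R/\mathbb Z$ is a constant speed parameter and $r$ is the normal coordinate for which $ds\,dr$ is the area element. Thus $g^\sharp=\mathrm{const}+b\one_{\{r<0\}}$ near the curve, with $b\ne0$.

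\begin{theorem}\label{thin}
Let $(q^\sharp,g^\sharp)$ be a smooth sharp front on $[0,T]$. Let $\mu$ be a probability measure with density in $C_c^\infty(-1,1)$, and let $y_0\in C^\infty(\T\times[-1,1])$ satisfy $\partial_\alpha y_0>0$. Define smooth data by keeping $q^\sharp(0)$ and replacing each jump $b\one_{\{r<0\}}$ with
\[
b\int \one_{\{r<\delta y_0(s,\alpha)\}}\,d\mu(\alpha).
\]
\begin{enumerate}[label=(\alph*)]
\item There are $\delta_0,T_0>0$ such that for $\delta\le\delta_0$ the classical solution $(q^\delta,g^\delta)$ exists on $[0,T_0]$. It keeps the same form, with a function $y^\delta(s,\alpha,t)$ in place of $y_0$. The functions $y^\delta$, $\partial_\alpha y^\delta$, $1/\partial_\alpha y^\delta$ and all their $s$-derivatives are bounded uniformly in $\delta$, and
\[
\|g^\delta-g^\sharp\|_{L^1}+\|q^\delta-q^\sharp\|_{H^3}\le C\delta.
\]
\item If $y_0=\alpha$ and $\int\alpha\,d\mu=0$, one can take $T_0=T$, and $|y^\delta-\alpha|\le C/|\log\delta|$.
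\end{enumerate}
\end{theorem}

Both theorems hold, with the same proofs, for compactly supported solutions of the surface quasi-geostrophic equation (SQG) in the plane. One drops $q$ and takes $\kk=(2\pi|x|)^{-1}$ and $R=0$ in \eqref{decomposition} below.

Some sign condition on the profile is to be expected, since a temperature filament of width $\delta$ is linearly unstable at rate $1/\delta$ (see \cite{hpgs}, \cite{hsz}). We do not treat potential vorticity which reaches the lids, and we do not address global regularity.

\subsection{Previous Results}
Bourgeois and Beale \cite{bb} studied the inviscid three-dimensional system with constant surface temperature. Global weak solutions are due to Puel and Vasseur \cite{pv} in the half-space and to Novack and Vasseur \cite{nv18} in the cylinder. For SQG, classical solutions go back to Constantin, Majda, and Tabak \cite{cmt}, and weak solutions to Resnick \cite{Resnick} and Marchand \cite{Marchand}. Sufficiently weak solutions are not unique \cite{bsv}, \cite{novack19}, \cite{bjn}. Below the Lipschitz threshold, SQG is ill-posed in Sobolev spaces \cite{cmz}, \cite{cmzo}, \cite{cmx}.

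To our knowledge, sharp fronts were the only general class of data below that threshold for which SQG was known to be well-posed. That theory is due to Rodrigo \cite{Rodrigo}, Gancedo \cite{Gancedo}, and C\'ordoba, C\'ordoba, and Gancedo \cite{ccg}; see also \cite{gnp}. The work closest to Theorem \ref{rough} is that of Jeon and Zlato\v s \cite{jz}, who use a layer cake decomposition to treat H\"older solutions with regular level sets. They ask for much less regularity of the level sets than we do, but they work with equations strictly less singular than SQG and with a H\"older exponent tied to the equation. Theorem \ref{rough} reaches SQG itself and every exponent.

Thin smooth fronts were introduced by C\'ordoba, Fefferman, and Rodrigo \cite{cfr} as a model for thin vortex tubes. Their asymptotics were developed in \cite{flr} and \cite{fr12}, and for more singular equations in \cite{kr}. Fefferman and Rodrigo \cite{fr15} constructed real analytic families whose lifespan does not depend on the thickness. Theorem \ref{thin} replaces analyticity by monotonicity and covers the whole lifespan of the sharp front.

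We borrow several ideas. The role of monotonicity is that of Rayleigh's stability criterion, as in Dritschel \cite{Dritschel} and in the work of Brenier \cite{Brenier} and Masmoudi and Wong \cite{mw} on the hydrostatic Euler equations. The symmetrization of the contour integral and the use of a constant speed parameter come from \cite{Gancedo}. The uniqueness proof combines the commutator of \cite{Resnick} and \cite{Marchand}, a distance-weighted error as in Fischer and Hensel \cite{fh}, and the argument of Yudovich \cite{Yudovich}.

Section 2 reduces (QG) to an equation for the isotherms, and Section 3 contains the main estimates. We prove Theorem \ref{rough} in Section 4 and Theorem \ref{thin} in Section 5. The appendix treats the surface kernel and the existence of sharp fronts.

\section{An Equation for the Isotherms}

\subsection{A Simple Case}
This subsection is only motivation. Consider SQG with $g=\int\one_{\{x_2<y(x_1,\alpha)\}}\,d\mu(\alpha)$, and write $s=x_1$. For long waves, the isotherms formally obey
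\[
y_t(\alpha)=\frac1\pi\int\big(y_s(\alpha)-y_s(\alpha')\big)\log|y(\alpha)-y(\alpha')|\,d\mu(\alpha').
\]
If $\mu\ge0$, this is a symmetric hyperbolic system in $L^2(\mu)$. High $s$-derivatives of $y$ are therefore controlled, as long as $y_\alpha$ is bounded below and has a moderate number of $s$-derivatives.

The difficulty is that $y_\alpha$ is not controlled by this energy. It solves $\partial_ty_\alpha=(vy_\alpha)_s$, where
\[
v_s(\alpha)=\frac1\pi\int\frac{y_s(\alpha)-y_s(\alpha')}{y(\alpha)-y(\alpha')}\,d\mu(\alpha').
\]
Bounding the quotient by $\partial_sy_\alpha$ loses a derivative. However, if the profile is $C^\gamma$, then $|\alpha-\alpha'|^{-\vartheta}$ is $\mu$-integrable for $\vartheta<\gamma$. We can then interpolate between the bound on $y_\alpha$ and a bound on $y$ with $1/\vartheta$ more derivatives, and this recovers the loss.

\subsection{Previous Results and Definitions}\label{definitions}
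As in \cite{nv18}, let $\Hilbert$ be the $H^1$ closure of the smooth, mean zero functions on the cylinder whose lateral trace depends only on $z$. Given $(q,g)$, the stream function is the unique $\Psi\in\Hilbert$ such that
\[
\int\left(\grad\Psi\cdot\grad\varphi+\lambda\Psi_z\varphi_z\right)=-\int(q-\beta_0x_2)\varphi+\int_\Sigma\lambda g\varphi+\int_0^hj\,\varphi|_{\partial\Omega}\,dz\qquad\forall\varphi\in\Hilbert.
\]
If the data violate the integral compatibility condition of \cite{nv18}, then $\cL(\Psi)$ is shifted by a constant. This constant is conserved and does not affect the transport equations, so we need not impose that condition.

\begin{definition}[\textbf{Solutions}]
A solution is \emph{classical} if $q$ and $g$ are $C^\infty$, $q$ is supported in $\cM$, and $g$ is compactly supported in $\Sigma$. A bounded pair $(q,g)$ is a \emph{renormalized solution} if, for each continuous $F$, the functions $F(q)$ and $F(g)$ solve the two transport equations weakly with data $F(q_0)$ and $F(g_0)$. Test functions are smooth up to the boundary. On the lids we only use test functions with $\grad\varphi$ compactly supported in $\Sigma$.
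\end{definition}

\begin{definition}[\textbf{Smooth Sharp Front}]
A pair $(q^\sharp,g^\sharp)$ is a \emph{smooth sharp front} if $q^\sharp$ is smooth, supported in $\cM$, and solves its transport equation, while $g^\sharp$ vanishes near $\partial\Omega$ and takes fixed values between finitely many disjoint, embedded closed curves $\Gamma(s,t)$. Each curve is smooth in $(s,t)$ and satisfies
\begin{equation}\label{sharp}
|\Gamma_s|=\ell(t),\qquad \Gamma_t\cdot\Gamma_s^\perp=\partial_s\big[\Psi^\sharp(\Gamma)\big].
\end{equation}
\end{definition}

Proposition \ref{kernelprop} associates to each lid a half-space kernel $N$ and its trace $\kk$. The trace is radial, $\hat\kk$ is a symbol of order $-1$, and on bounded sets
\begin{equation}\label{kernel}
|\partial^\beta\kk(x)|\lesssim|x|^{-1-|\beta|},\qquad \kk(x)=c_0|x|^{-1}+O(|x|^{-1/2}),\qquad c_0>0.
\end{equation}
We extend $g$ by zero and write, on each lid,
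\begin{equation}\label{decomposition}
\Psi=\kk*g+R.
\end{equation}
We also set $\|g\|_*=\sup\{\int g\varphi:\|\varphi\|_{C^1}\le1\}$.

\begin{lemma}\label{elliptic}
Let $\cC\subset\Sigma$ be compact and let $q$ be supported in $\cM$. If $j=0$ and $\beta_0=0$, then for every $k\ge0$
\[
\|\grad R\|_{C^k(\cC)}\lesssim\|q\|_{L^2}+\|g\|_{L^1},\qquad \|u\|_{H^{k+1}(\cM)}\lesssim\|q\|_{H^k}+\|g\|_{L^1}.
\]
If $g$ is supported in $\cC$, then $\|g\|_{L^1}$ may be replaced by $\|g\|_*$. General $j$ and $\beta_0$ add to $\Psi$ a fixed function which is smooth on $\cC$ and on $\cM$.
\end{lemma}

\begin{proof}
The lateral condition is preserved by cutoffs in $z$ and by vertical translations. Difference quotients therefore bound $\partial_z^i\nabla\Psi$, $i\le k+1$, in $L^2$ of a slab, in terms of $\|\Psi\|_{L^2}$, $\|\cL\Psi\|_{H^k}$, and $j$. On each horizontal slice $\Psi$ is constant on $\partial\Omega$ and $\lap\Psi=\cL\Psi-\partial_z(\lambda\Psi_z)$, so the planar Dirichlet theory bounds the remaining derivatives of order $k+2$.

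When $g=0$, $j=0$, and $k=0$, this argument applies on the whole cylinder after even reflection, because the reflected $\lambda$ is Lipschitz. Thus every $L^2$ source produces a solution in $H^2\subset C^0$. By duality, the part of $\Psi$ generated by $g$ is bounded in $L^2$ by $\|g\|_{L^1}$. This proves the second estimate.

Near a lid, $\cL(\Psi-N*g)$ is constant, and the Neumann datum of $\Psi-N*g$ is the convolution of $g$ with a Schwartz function. Since $N\in L^2_{loc}$, local regularity for the Neumann problem gives the first estimate.

If $g$ is supported in $\cC$, subtract instead $\chi\,(N*g)$ for each lid, where $\chi$ is a cutoff equal to one near $\cC$ and vanishing near the wall and on $\cM$. The data of the remainder are obtained by integrating $g$ against smooth kernels, so they are bounded in every norm by $\|g\|_*$. The last assertion follows from the same local regularity.
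\end{proof}

Lemma \ref{elliptic} and the usual commutator and logarithmic estimates give, for $k\ge3$ and $g$ supported in a fixed compact set,
\begin{equation}\label{standard}
\begin{aligned}
\tfrac{d}{dt}\|q\|_{H^k}&\lesssim(1+\|q\|_{H^3})\|q\|_{H^k},\\
\tfrac{d}{dt}\|g\|_{H^k}&\lesssim\big(1+\|\grad g\|_{L^\infty}\log(2+\|g\|_{H^3})\big)\|g\|_{H^k}.
\end{aligned}
\end{equation}
The constants depend on the solution only through that set, $\|q\|_{L^2}$, and $\|g\|_{L^\infty}$. The standard iteration, as in \cite[Section 3]{nv19}, then produces a local classical solution from smooth data. By \eqref{standard}, it continues for as long as $\|q\|_{H^3}+\|\grad g\|_{L^\infty}$ stays bounded and the support of $g$ stays in a compact subset of $\Sigma$.

\subsection{Contour Dynamics}\label{contour}
A \emph{chart} is a smooth embedding $\Xi(\cdot,t):\T\times I\to\Sigma$ with Jacobian one, where $I$ is a compact interval. We work in one of two settings.
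\begin{enumerate}[label=(\Alph*)]
\item $\delta=1$, and $\Xi$ does not depend on time.
\item $0<\delta\le1/3$, and $\Xi=\Gamma+\mathsf n\,\Gamma_s^\perp/\ell$ follows a smooth sharp front. Here $\mathsf n$ is determined by $r=\ell(\mathsf n-\varkappa\mathsf n^2/2)$, with $\varkappa$ the curvature.
\end{enumerate}
In (B) the velocity of the chart is divergence free, and by \eqref{sharp} it has no net flux through $\Gamma$. It therefore has a smooth stream function $G$. In (A) we put $G=0$. Particles move by $\dot s=-H_r$, $\dot r=H_s$, where $H=\Psi\circ\Xi-G$.

Consider a classical solution and a smooth family of material curves
\[
r=Y(s,\alpha,t)=\delta y(s,\alpha,t),\qquad y_\alpha>0.
\]
The label $\alpha$ ranges over a compact interval $J$, and $Y$ takes values in a compact interval $I_0$ interior to $I$. Suppose that on the chart
\begin{equation}\label{layercake}
g=b\Theta+g_1,\qquad\Theta=\int\one_{\{r<Y(s,\alpha,t)\}}\,d\mu(\alpha),\qquad\mu([\alpha-\rho,\alpha+\rho])\le A\rho^\gamma
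\end{equation}
for all $\alpha$ and $\rho$. Here $b$ is a constant, $g_1$ is smooth, and $\mu\ge0$ has a smooth density supported in the interior of $J$. In (B), $\mu$ has mass one.

Take a cutoff $\chi$ supported in the interior of $I$ and equal to one near $I_0$, and define the symmetric kernel
\[
K(s,r,s',r')=b\,\chi(r)\chi(r')\,\kk\big(\Xi(s,r)-\Xi(s',r')\big).
\]
On $\T\times I_0$ we then have
\[
H=\iint K(s,r,s',r')\Theta(s',r')\,ds'dr'+S,
\]
where $S$ collects $R$, $-G$, and $\kk*(g-b\chi\Theta)$. Since $g-b\chi\Theta=g_1$ near $\T\times I_0$, all derivatives of $S$ are bounded in terms of $\|g\|_{L^\infty}$, $\|q\|_{L^2}$, and the derivatives of $g_1$.

Let $D_s=\partial_s+\partial_{s'}$ and $D_r=\partial_r+\partial_{r'}$. We write $a\in\cK^{\,p}$ if $a$ vanishes for $r'$ near $\partial I$, is smooth off the diagonal, and satisfies
\[
|D_s^iD_r^k\partial^\beta a|\lesssim(|s-s'|+|r-r'|)^{p-|\beta|}\qquad\text{for all }i,k,\beta.
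\]
Near the diagonal, $|\Xi(s,r)-\Xi(s',r')|^2$ is a positive definite quadratic form in $(s-s',r-r')$ with smooth coefficients. The operators $D_s$ and $D_r$ act only on the coefficients. Hence $K\in\cK^{-1}$ by \eqref{kernel}. In (B), freezing the coefficients at $s'=s$, $r=r'=0$ gives the form
\begin{equation}\label{form}
\ell^2(s-s')^2+\ell^{-2}(r-r')^2,
\end{equation}
whose coefficients do not depend on $s$. As $\kk$ is radial, it follows that
\begin{equation}\label{gain}
D_s^kK\in r\cK^{-1}+\cK^0\qquad\text{in (B), for all }k\ge1.
\end{equation}

From now on a prime denotes evaluation at $(s',\alpha')$, and $\iint$ denotes integration against $ds'\,d\mu(\alpha')$. For $a\in\cK^{-1}$ and $f=f(s,\alpha)$, set
\[
a[Y]=a(s,Y,s',Y'),\qquad L_af=\iint(f'-f)\,a[Y],\qquad Q_a=\iint\int_{r'<Y'}a(s,Y,s',r')\,dr'.
\]
The function $Q_a$ is bounded. To differentiate it, move the derivative onto $\Theta$, and use that $\partial_{r'}\Theta\,dr'=-d\mu'$ and $\partial_{s'}\Theta\,dr'=Y_s'\,d\mu'$ under the substitution $r'=Y'$. This gives
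\begin{equation}\label{identity}
\partial_sQ_a=\delta L_ay_s+\delta y_sQ_{D_ra}+Q_{D_sa}.
\end{equation}
For $k\ge0$ define
\[
W_k=Q_{D_s^kK}+(\partial_s^kS)(s,Y),\qquad B_k=Q_{D_rD_s^kK}+(\partial_s^k\partial_rS)(s,Y).
\]
A material curve satisfies $Y_t=\partial_s[H(s,Y)]$. Writing $v=H_r(s,Y)$, we arrive at
\begin{equation}\label{system}
\delta y_t=\partial_sW_0,\qquad\partial_ty_\alpha=(vy_\alpha)_s,\qquad v=B_0-V,\qquad V=\iint K[Y].
\end{equation}
In particular, $\int y\,ds$ is conserved for each $\alpha$.

\section{Regularity Along the Isotherms}

Fix an integer $n>4+1/\gamma$ and put $m=2n-1$. In this section we assume that, on a bounded time interval, each derivative of $S$ is bounded and
\begin{equation}\label{bootstrap}
\sup_{\alpha\in J}\Big(\|y\|_{H^{n+1}(\T)}+\|y_\alpha\|_{H^{n+1}(\T)}+\|1/y_\alpha\|_{L^\infty(\T)}\Big)\le M.
\end{equation}
Implicit constants may depend on $M$, $n$, $A$, $\gamma$, $b$, the chart, the initial curves, the length of the interval, and the bounds for $S$. They do not depend on $\delta$ or on any other information about $\mu$. We write
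\begin{gather*}
\|f\|_\mu^2=\int\|f(\cdot,\alpha)\|_{L^2(\T)}^2\,d\mu,\qquad\langle f\rangle=\int f\,d\mu,\\
e_l(\alpha)=\|y_s(\cdot,\alpha)\|_{H^{l-1}(\T)},\qquad E_l^2=\int e_l^2\,d\mu.
\end{gather*}
The symbol $O_l$ denotes a function whose $L^2(\T)$ norm is $\lesssim e_l(\alpha)+E_l$ for every $\alpha\in J$.

\subsection{Kernel Estimates}
Let $\cD=\partial_s+\partial_{s'}$ act on functions of $(s,\alpha,s',\alpha')$, and set
\[
d=|s-s'|+\delta|\alpha-\alpha'|,\qquad\omega=\frac1{\sqrt d}+\frac{\delta}{d(d+\delta)}.
\]
By \eqref{bootstrap}, $d\approx|s-s'|+|Y-Y'|$. We also have
\begin{equation}\label{low}
\begin{gathered}
|\partial_s^iy'-\partial_s^iy|\lesssim|s-s'|+|\alpha-\alpha'|\qquad(i\le n),\\
1+\frac\delta d+\frac{\delta(|s-s'|+|\alpha-\alpha'|)}{d^2}\lesssim\omega.
\end{gathered}
\end{equation}
Call $a\in\cK^{-1}$ \emph{mild} if $|(D_s^ka)[Y]|\lesssim\omega$ for every $k\ge0$. Finally, put
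\[
k_\delta=0\ \text{ in (A)},\qquad k_\delta(\sigma)=\frac{bc_0}{\ell(|\sigma|+\delta)}\ \text{ in (B)},\qquad\Lambda=\int_\T k_\delta.
\]
In (B), $|\Lambda|\approx|\log\delta|$.

\begin{lemma}\label{kernels}
Let $a\in\cK^{-1}$.
\begin{enumerate}
\item For every $\alpha\in J$, $\iint\omega\lesssim1$ and $\big\|\iint\omega|f'|\big\|_{L^2(\T)}\lesssim\|f\|_\mu$.
\item For $1\le k\le m$,
\begin{equation}\label{chain}
\big|\cD^k(a[Y])-(D_s^ka)[Y]\big|\lesssim\sum_{i=1}^k\left(\frac{\delta|\partial_s^iy|}{d}+\frac{\delta|\partial_s^iy'-\partial_s^iy|}{d^2}\right).
\end{equation}
The right side is $\lesssim\omega$ if $k\le n$.
\item The kernels $\delta a$ and $D_sK$ are mild, and $|K[Y]-k_\delta(s-s')|\lesssim\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Direct integration gives $\int\omega\,ds'\lesssim1+\log(1+|\alpha-\alpha'|^{-1})$. By \eqref{layercake}, this is bounded in $L^2(d\mu')$ uniformly in $\alpha$. Apply Young's inequality in $s$ and Cauchy--Schwarz in $\alpha'$.

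(2) We have
\[
\cD(a[Y])=(D_sa)[Y]+\delta y_s(D_ra)[Y]+\delta(y_s'-y_s)(\partial_{r'}a)[Y].
\]
Iterating, each term of $\cD^k(a[Y])$ other than $(D_s^ka)[Y]$ is a kernel times a nonempty product of factors $\delta\partial_s^iy$ and $\delta(\partial_s^iy'-\partial_s^iy)$, of total order at most $k$. The kernel is $O(d^{-1-p})$ if there are $p$ factors of the second kind. Keep one factor of highest order. The others have order at most $n$, so they are $O(1)$ and $O(d)$ respectively. This proves \eqref{chain}, and the last assertion follows from \eqref{low}.

(3) The kernel $\delta a$ is mild because $\delta/d\lesssim\omega$. This also proves the other claims in (A). In (B), $D_sK$ is mild by \eqref{gain}, since $|Y|\lesssim\delta$. By \eqref{kernel} and \eqref{form},
\[
K[Y]=bc_0\big(\ell^2(s-s')^2+\ell^{-2}(Y-Y')^2\big)^{-1/2}+O\big(\delta/d+d^{-1/2}\big).
\]
The square root is comparable to $d$. It differs by $O(\delta)$ from $\ell(|s-s'|+\delta)$, which is comparable to $d+\delta$. The claim follows.
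\end{proof}

We record three consequences. For every $\alpha\in J$,
\begin{equation}\label{Lstructure}
\big\|L_Kf-k_\delta*\langle f\rangle+Vf\big\|_{L^2(\T)}\lesssim\|f\|_\mu,\qquad V=\Lambda+O(1),\qquad V_s=O(1).
\end{equation}

\subsection{Higher Regularity}

\begin{lemma}\label{differentiated}
For $1\le l\le m$, the function $f=\partial_s^ly$ satisfies
\[
f_t=L_Kf_s+B_0f_s+\delta^{-1}W_{l+1}+O_l.
\]
Moreover $\partial_s^lB_0=B_l+O_l$, and $\partial_sB_0$ and each $B_k$ are bounded.
\end{lemma}

\begin{proof}
Put $\cN_l=\sum_{i=1}^l\iint\omega\,(|\partial_s^iy|+|\partial_s^iy'|)$. By Lemma \ref{kernels}(1), $\cN_l=O_l$, and $\cN_l$ is bounded if $l\le n$.

\emph{Step 1: Commutators.} Suppose that $a\in\cK^{-1}$ and $D_sa$ is mild. For $l\le m$,
\[
\partial_s^lL_ay_s-L_a\partial_s^{l+1}y=\sum_{k=1}^l\binom lk\iint\big(\partial_s^{l+1-k}y'-\partial_s^{l+1-k}y\big)\,\cD^k(a[Y]).
\]
If $k\le n$, the kernel is $O(\omega)$. If $k>n$, the part $(D_s^ka)[Y]$ is still $O(\omega)$. In that case $l+1-k\le n$, so the first factor is $O(|s-s'|+|\alpha-\alpha'|)$. By \eqref{low}, its product with the right side of \eqref{chain} is bounded by the integrand of $\cN_l$. Hence
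\begin{equation}\label{commutator}
|\partial_s^lL_ay_s-L_a\partial_s^{l+1}y|\lesssim\cN_l,\qquad\text{and}\qquad|\partial_s^{l-1}L_ay_s|\lesssim\cN_l\ \text{ if $a$ is mild.}
\end{equation}

\emph{Step 2: Potentials.} Call $W=Q_a+F(s,Y)$ a potential if $a\in\cK^{-1}$ and $F$ is smooth with bounded derivatives. Write $W^{(k)}=Q_{D_s^ka}+(\partial_s^kF)(s,Y)$, which is bounded. Iterating \eqref{identity} gives
\begin{equation}\label{iterated}
\partial_s^lW=W^{(l)}+\delta\sum_{k=0}^{l-1}\partial_s^{l-1-k}\big(L_{D_s^ka}y_s+y_s\widetilde W_k\big),
\end{equation}
where $\widetilde W_k=Q_{D_rD_s^ka}+(\partial_s^k\partial_rF)(s,Y)$ is again a potential.

We claim that $\partial_s^lW$ is bounded for $l\le n$, and that $\partial_s^lW=W^{(l)}+O_l$ for $1\le l\le m$. Once this is known for $k$ derivatives, we have
\begin{equation}\label{product}
\partial_s^iy\;\partial_s^kW=O_l\qquad\text{whenever }1\le i\le l,\quad k\le l,\quad i+k\le m+1.
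\end{equation}
Indeed, either $k\le n$ and the second factor is bounded, or $i\le n$, the first factor is bounded, and the second is $O(1)+O_k$. The claim now follows by induction on $l$ from \eqref{iterated}, using \eqref{product} and applying \eqref{commutator} to the mild kernels $\delta D_s^ka$. This gives the assertions about $B_0$.

\emph{Step 3: The equation.} By \eqref{system} and the identity \eqref{iterated},
\[
f_t=\delta^{-1}W_{l+1}+\sum_{k=0}^l\partial_s^{l-k}\big(L_{D_s^kK}y_s+B_ky_s\big).
\]
Since $D_sK$ is mild, \eqref{commutator} and \eqref{product} show that the term $k=0$ equals $L_Kf_s+B_0f_s+O_l$ and that the other terms are $O_l$.
\end{proof}

The next lemma contains the cancellation due to monotonicity. Its second part controls each single curve, at the cost of one derivative.

\begin{lemma}\label{linear}
Suppose that $f_t=L_Kf_s+B_0f_s+F$. Then
\[
\tfrac d{dt}\|f\|_\mu\lesssim\|f\|_\mu+\|F\|_\mu,
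\]
and for every $\alpha\in J$,
\[
\tfrac d{dt}\|f-\langle f\rangle\|_{L^2(\T)}\lesssim\|f-\langle f\rangle\|_{L^2(\T)}+\|f_s\|_\mu+\|F\|_{L^2(\T)}+\|F\|_\mu.
\]
\end{lemma}

\begin{proof}
Since $K[Y]$ is symmetric,
\begin{align*}
\int fL_Kf_s\,ds\,d\mu&=-\frac14\int\iint\cD\big[(f-f')^2\big]K[Y]\,ds\,d\mu\\
&=\frac14\int\iint(f-f')^2\,\cD(K[Y])\,ds\,d\mu.
\end{align*}
This is $O(\|f\|_\mu^2)$ because $|\cD(K[Y])|\lesssim\omega$. Integrating by parts in the term $B_0f_s$ gives the first estimate.

By \eqref{Lstructure}, up to errors allowed in the second estimate,
\[
f_t=k_\delta*\langle f_s\rangle+vf_s,\qquad\langle f\rangle_t=k_\delta*\langle f_s\rangle-\Lambda\langle f_s\rangle.
\]
The difference of the right sides is $v(f-\langle f\rangle)_s+(v+\Lambda)\langle f_s\rangle$. Both $v+\Lambda$ and $v_s$ are bounded, so an integration by parts finishes the proof.
\end{proof}

We now carry out the interpolation described in Section 2.1. Set
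\[
e=\sup_{\alpha\in J}e_{m-1}(\alpha),\qquad\Pi_k=\sup_{\alpha\in J}\|y_\alpha\|_{H^k(\T)},\qquad v_l=B_l-\iint(D_s^lK)[Y].
\]
For $l\ge1$, the function $v_l$ is bounded.

\begin{lemma}\label{velocity}
Let $k\in\{n+1,n+2\}$ and $\vartheta=1/(m-1-k)$. For $1\le l\le k+1$ and every $\alpha\in J$,
\[
\|\partial_s^lv-v_l\|_{L^2(\T)}\lesssim e+\Pi_k^{1-\vartheta}e^\vartheta.
\]
\end{lemma}

\begin{proof}
The choice of $n$ gives $\vartheta<\gamma$ and $k+2\le m-1$. By Lemma \ref{differentiated} and \eqref{chain}, it suffices to bound $\iint\delta d^{-2}|\partial_s^iy'-\partial_s^iy|$ in $L^2(\T)$ for $1\le i\le k+1$. Interpolation between $H^{k-1}$ and $H^{m-2}$ gives
\[
\|y_s(\cdot,\alpha)-y_s(\cdot,\alpha')\|_{H^k}\lesssim\big(\Pi_k|\alpha-\alpha'|\big)^{1-\vartheta}e^\vartheta.
\]
Thus, for fixed $\sigma=s-s'$,
\[
\|\partial_s^iy'-\partial_s^iy\|_{L^2(ds)}\lesssim|\sigma|\,e+|\alpha-\alpha'|^{1-\vartheta}\,\Pi_k^{1-\vartheta}e^\vartheta.
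\]
For the first term, use $\delta|\sigma|d^{-2}\lesssim\omega$. For the second, use $\int\delta d^{-2}\,d\sigma\lesssim|\alpha-\alpha'|^{-1}$ together with $\int|\alpha-\alpha'|^{-\vartheta}\,d\mu'\lesssim1$.
\end{proof}

The second equation in \eqref{system} gives, with constants depending only on $k$,
\begin{equation}\label{transport}
\begin{aligned}
\tfrac d{dt}\|y_\alpha\|_{H^k}&\le C_k\big(\|v_s\|_{L^\infty}\|y_\alpha\|_{H^k}+\|v_s\|_{H^k}\|y_\alpha\|_{L^\infty}\big),\\
\tfrac d{dt}\|1/y_\alpha\|_{L^\infty}&\le\|v_s\|_{L^\infty}\|1/y_\alpha\|_{L^\infty}.
\end{aligned}
\end{equation}

\begin{prop}[\textbf{Propagation of Regularity}]\label{propagation}
Assume in addition that $|W_l|\lesssim\delta$ for every $l\ge1$.
\begin{enumerate}
\item The left side of \eqref{bootstrap} is at most $C_0+Ct$, where $C_0$ depends only on the initial curves, $n$, and the mass of $\mu$. If $y=\alpha$ initially, then $|y-\alpha|\lesssim t$.
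\item All $s$-derivatives of $y$ and $y_\alpha$ are bounded on the whole time interval.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{linear} to $f=\part_s^ly$, using Lemma \ref{differentiated}. Summing the first estimate over $1\le l\le m$ and applying Gr\"onwall's inequality gives $E_m\lesssim1$. Summing the second over $1\le l\le m-1$ then gives $e\lesssim1$.

The right sides in Lemma \ref{linear} are now bounded. Hence $e(t)\le C_1e(0)+Ct$, where $C_1$ depends only on $n$ and the mass of $\mu$. Since $\int y\,ds$ is conserved, this bounds $y$ as claimed. Lemma \ref{velocity} with $k=n+1$ gives $\|v_s\|_{H^{n+1}}\lesssim1$, and \eqref{transport} completes the proof of (1).

With $k=n+2$, Lemma \ref{velocity} gives $\|v_s\|_{H^{n+2}}\lesssim1+\Pi_{n+2}$. By \eqref{transport} and Gr\"onwall's inequality, $\Pi_{n+2}$ is bounded on the whole interval. Thus \eqref{bootstrap} holds with $n+1$ in place of $n$ and a larger $M$. Induction on $n$ proves (2).
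\end{proof}

\section{Construction of a H\"older Solution}

We prove Theorem \ref{rough}. Choose a finite union $\cJ$ of compact intervals of regular values of $\Phi_0$ which contains the part of its range outside $\mathcal V$. For $0\le i\le5$, let $\cJ_i$ be the closed $(i+1)\rho_0$-neighborhood of $\cJ$. We take $\rho_0$ so small that the intervals stay disjoint and contain no critical value.

Until Claim 4 we assume that $P$ is smooth. Constants may depend on $P$ only through $\|P\|_{C^\gamma}$ and its derivatives outside $\cJ_0$. Let $(q,g)$ be the classical solution, and let $\Phi$ be transported by $u$ with initial value $\Phi_0$, so that $g=P(\Phi)$. Fix a compact neighborhood $\cC\subset\Sigma$ of the support of $\Phi_0$.

\medskip
\noindent\textbf{Claim 1:} \emph{Suppose that $|\grad\Phi|\le M_1$ and $\Phi$ is supported in $\cC$ on $[0,t_1]$, where $t_1\le1$. Then all spatial derivatives of $\Phi$ and $u$ are bounded on $\cC\cap\{\Phi\notin\cJ_2\}$, with bounds depending on $M_1$.}

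\begin{proof}
The sets $\cU_i=\{\operatorname{dist}(\Phi,\cJ_1)>2^{-i}\rho_0\}$, $i\ge0$, move with the flow, and $\cU_0=\{\Phi\notin\cJ_2\}$. A ball of radius $c2^{-i}$ centered in $\cU_i\cap\cC$ lies in $\cU_{i+1}$. Fix $k\ge2$ and $2\le p<\infty$, and put $N_i=\|\grad^k\Phi\|_{L^p(\cU_i)}$. We show by induction on $k$ that $N_i\le Ce^{Ci}$ for every such $p$.

Apply the Calder\'on--Zygmund inequality locally, on a cover by such balls with bounded overlap. Terms containing only lower derivatives of $\Phi$ are $O(e^{Ci})$, by H\"older's inequality and the inductive hypothesis. We obtain
\[
\|\grad^ku\|_{L^p(\cU_i\cap\cC)}\le CN_{i+1}+Ce^{Ci}.
\]
Differentiating the transport equation for $\Phi$ then gives
\begin{equation}\label{nested}
\tfrac d{dt}N_i\le C\|\grad u\|_{L^\infty(\cU_i\cap\cC)}N_i+CN_{i+1}+Ce^{Ci}.
\end{equation}

Begin with $k=2$ and $p=4$. About each point of $\cU_i\cap\cC$, the function $g$ is uniformly Lipschitz on a ball of fixed radius. On the ball of radius $c2^{-i}$, Morrey's inequality bounds $\grad g$ in $C^{1/2}$ by $C(1+N_{i+1})$. Splitting the singular integral in the usual way gives
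\[
\|\grad u\|_{L^\infty(\cU_i\cap\cC)}\le C\big(1+i+\log(1+N_{i+1})\big).
\]
It follows that $X(t)e^{a(t)i}$ is a strict supersolution of \eqref{nested} if
\[
\dot a=C'a,\qquad\dot X=C'X(\log X+e^a),
\]
with $C'$, $a(0)$, and $X(0)$ large. The solution is smooth, so $N_i$ is bounded in $i$, and a first contact could occur only at a finite index. Thus $N_i\le Xe^{ai}$, and $|\grad u|\lesssim1+i$ on $\cU_i\cap\cC$. With this bound, the same comparison applies to every $k$ and $p$. Sobolev embedding on $\cU_1$ finishes the proof.
\end{proof}

Each component of $\Phi_0^{-1}(\cJ_5)$ is an annulus, and there are finitely many. On each one, action-angle coordinates give a chart of type (A) in which $\Phi_0$ is a monotone function of $r$ with nonvanishing derivative. Let $J$ be the interval corresponding to $\cJ_4$, choose $I_0$ containing $J$ in its interior, and follow the level curves of $\Phi$ which start from $y=\alpha$.

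Write $P=P_1+P_2$ with $dP_1=\eta\,dP$, where $0\le\eta\le1$ is smooth, equals one near $\cJ_2$, and is supported in $\cJ_3$. As long as the curves of every chart remain graphs in $\T\times I_0$, the representation \eqref{layercake} holds with $b=\pm1$ and $g_1=P_2(\Phi)+\mathrm{const}$. Here $\mu$ is the image of $dP_1$ in the label $\alpha$, and $A\lesssim\|P\|_{C^\gamma}$.

\medskip
\noindent\textbf{Claim 2:} \emph{There is a uniform time $T_0>0$ on which the classical solution exists and satisfies the bounds of Claim 1 and Proposition \ref{propagation}.}

\begin{proof}
We use a continuity argument. Suppose that on $[0,t_1]$ the hypotheses of Claim 1 hold, and that in every chart the curves are graphs in $\T\times I_0$ satisfying \eqref{bootstrap}. Since $P_2$ is locally constant near $\cJ_2$, Claim 1 bounds $g_1$, and hence $S$, in every norm. As $\delta=1$, the condition $|W_l|\lesssim\delta$ is automatic. So Proposition \ref{propagation} applies.

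Take $M=2C_0$. For small $t_1$, part (1) of the proposition strictly improves \eqref{bootstrap} and keeps the curves in the interior of $\T\times I_0$. On $\{\Phi\in\cJ_4\}$ we have $|\grad\Phi|\le C(1+|y_s|)/y_\alpha$, which is bounded in terms of $M$ and $\Phi_0$ alone. On $\{\Phi\notin\cJ_2\}$, Claim 1 gives $|\grad\Phi|\le e^{Ct}\|\grad\Phi_0\|_{L^\infty}$. Choosing $M_1$ large and then $t_1$ small improves the bound on $\grad\Phi$.

Finally, $u$ is bounded on $\cC$ because $g$ is bounded in $C^\gamma$, so the support of $\Phi$ stays in the interior of $\cC$ for a uniform time. By \eqref{standard}, all Sobolev norms of $q$ are bounded for a uniform time. The continuation criterion after \eqref{standard} completes the argument. Only finitely many derivatives of $S$ were used to determine $T_0$.
\end{proof}

\noindent\textbf{Claim 3:} \emph{The estimate in Theorem \ref{rough}(b) holds, with a uniform constant.}

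\begin{proof}
Set $w=\tilde g-g$ and $U=\tilde u-u$. Testing the equation for $\tilde q^2$ against functions of $z$ shows that $\tilde q$ remains supported in $\cM$ and that $\|\tilde q\|_{L^2}$ is conserved. Testing the equation for $\tilde q$ against $q$ and using Lemma \ref{elliptic}, we get
\begin{equation}\label{qdifference}
\tfrac d{dt}\|\tilde q-q\|_{L^2}^2=-2\int(\tilde q-q)\,U\cdot\grad q\lesssim\|\tilde q-q\|_{L^2}^2+\|w\|_{L^1}^2.
\end{equation}

\emph{Step 1: The functional.} Let $\kappa$ range over a bounded interval containing all values of $g$ and $\tilde g$. Put $w_\kappa=\one_{\{\tilde g>\kappa\}}-\one_{\{g>\kappa\}}$, so that $w=\int w_\kappa\,d\kappa$. At a given point, all nonzero $w_\kappa$ have the same sign. Almost every $\kappa$ in the range of $g$ equals $P(a)$ for exactly one $a$. We say that $\kappa$ is of type I if $a\in\cJ_3$. All other $\kappa$ are of type II. Split $w=w_{\rm I}+w_{\rm II}$ accordingly.

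Let $\zeta$ be smooth, odd, and nondecreasing, equal to the identity near zero, and equal to $\pm\zeta_0$ outside a sufficiently small fixed interval. We define a smooth function $\phi_\kappa$ which is negative exactly on $\{g>\kappa\}$.
\begin{itemize}
\item For type I, let $\phi_\kappa=b\,\zeta(r-y(s,\alpha,t))$ near each component $r=y(s,\alpha,t)$ of $\{\Phi=a\}$, and let $\phi_\kappa=\pm\zeta_0$ elsewhere.
\item For type II, let $\phi_\kappa=\zeta(a-\Phi)$. If $\kappa$ is outside the range of $g$, let $\phi_\kappa=\pm\zeta_0$.
\end{itemize}
For $\kappa$ in the range of $g$ we have $|\phi_\kappa|\approx\min(|\Phi-a|,1)$. Define
\[
\mathfrak e=\int\phi_\kappa w_\kappa\,d\kappa=\int|\phi_\kappa||w_\kappa|\,d\kappa,\qquad X=\int_\Sigma\mathfrak e+\|\tilde q-q\|_{L^2}^2.
\]
Initially $\int\mathfrak e\lesssim\|\tilde g_0-g_0\|_{L^1}$.

At a point where $\Phi\notin\cJ_1$, the set of $\kappa$ with $|\phi_\kappa|\le\rho$ has measure $O(\rho)$, since $P$ is Lipschitz outside $\cJ_0$. Hence $|w|\lesssim\rho+\mathfrak e/\rho$ there, for all $\rho>0$. At a point where $\Phi\in\cJ_2$, each $\kappa$ of type II has $|\phi_\kappa|\gtrsim1$. Therefore
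\begin{equation}\label{pointwise}
w^2\lesssim\mathfrak e\ \text{ on }\{\Phi\notin\cJ_1\},\qquad|w_{\rm II}|\lesssim\mathfrak e\ \text{ on }\{\Phi\in\cJ_2\}.
\end{equation}

For type I, the set $\{|\phi_\kappa|\le\rho\}$ lies in strips of width $O(\rho)$ about uniformly Lipschitz curves. It has area $O(\rho)$, so $\|w_{\rm I}\|_{L^1}\lesssim\rho+X/\rho$. Together with \eqref{pointwise}, this gives
\begin{equation}\label{coercive}
\|w\|_{L^1}^2+\|w\|_{L^2(\{\Phi\notin\cJ_1\})}^2\lesssim X.
\end{equation}

On each lid let $\mathcal I(F)=\int\!\!\int F(x)F(x')|x-x'|^{-1}\,dx\,dx'$. The integral of $|x-x'|^{-1}$ over the strips above is $O(\rho\log(2+1/\rho))$. By symmetry we may restrict to $|\phi_\kappa(x')|\le|\phi_\kappa(x)|$, and so for type I
\[
\mathcal I(|w_\kappa|)\lesssim\int|w_\kappa||\phi_\kappa|\log\Big(2+\frac1{|\phi_\kappa|}\Big)\lesssim\log\Big(2+\frac1\rho\Big)\Big(\rho^2+\int|w_\kappa||\phi_\kappa|\Big).
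\]
The form $\mathcal I$ is positive, hence convex. Integrating in $\kappa$ and taking $\rho=X^{1/2}$ yields
\begin{equation}\label{riesz}
\mathcal I(|w_{\rm I}|)\lesssim X\log(2+1/X).
\end{equation}

\emph{Step 2: The evolution.} The function $\one_{\{\tilde g>\kappa\}}$ is transported by $\tilde u$, by dominated convergence. Also,
\[
\int\one_{\{g>\kappa\}}U\cdot\grad\phi_\kappa=\int U\cdot\grad\min(\phi_\kappa,0)=0.
\]
Hence
\begin{equation}\label{evolution}
\frac d{dt}\int\mathfrak e=\int\!\!\int w_\kappa(\partial_t+u\cdot\grad)\phi_\kappa\,dx\,d\kappa+\int\!\!\int w_\kappa\,U\cdot\grad\phi_\kappa\,dx\,d\kappa.
\end{equation}
In the first term, type II contributes nothing. For type I, consider a particle on the curve labeled $\alpha'$. The material derivative of $r-y(s,\alpha,t)$ there is
\[
y_t(s,\alpha')-y_t(s,\alpha)-v(s,\alpha')\big(y_s(s,\alpha')-y_s(s,\alpha)\big).
\]
Since $v$, $\partial_sy_\alpha$, and $\partial_ty_\alpha=(vy_\alpha)_s$ are bounded, this is $O(|\alpha-\alpha'|)=O(|\phi_\kappa|)$. So the first term in \eqref{evolution} is $O(X)$.

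For the second term we use two facts about a singular integral $F=\partial_i\kk*f$ with $|f|\lesssim|w|$. First, $\|F\|_{L^p}\lesssim p$ for $p\ge2$. As $\mathfrak e$ is bounded, $\int\mathfrak e|F|\lesssim pX^{1-1/p}$, and we may optimize in $p$. Second, the sets $\{\Phi\in\cJ_1\}$ and $\{\Phi\notin\cJ_2\}$ are a fixed distance apart, so \eqref{coercive} controls $F$ on the latter. Thus
\begin{equation}\label{twofacts}
\int\mathfrak e|F|\lesssim X\log(2+1/X),\qquad\|F\|_{L^2(\{\Phi\notin\cJ_2\})}\lesssim X^{1/2}.
\end{equation}
By Lemma \ref{elliptic}, $U=\grad^\perp\kk*w+O(X^{1/2})$ on $\cC$, so $U\one_\cC$ also satisfies \eqref{twofacts}.

For type II, $\grad\phi_\kappa$ is bounded and supported in $\cC\cap\{\Phi\notin\cJ_2\}$. The contribution is $O(X)$ by \eqref{coercive} and \eqref{twofacts}.

For type I, define in each chart the field $\mathbf n=b(\grad r-y_s\grad s)$, with $y_s$ evaluated on the curve through the given point. Multiply it by a cutoff in $\Phi$ which equals one on $\cJ_3$ and is supported in the interior of $\cJ_4$. Then $\mathbf n$ is uniformly Lipschitz, and $|\grad\phi_\kappa-\mathbf n|\lesssim|\phi_\kappa|\one_\cC$. Up to an error $O(X\log(2+1/X))$, the contribution of type I is therefore
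\[
\int w_{\rm I}\,\mathbf n\cdot\grad^\perp\kk*w_{\rm I}+\int w_{\rm I}\,\mathbf n\cdot\grad^\perp\kk*w_{\rm II}.
\]
Because $\grad^\perp\kk$ is odd, the first integral equals
\[
\frac12\int\!\!\int w_{\rm I}(x)w_{\rm I}(x')\big(\mathbf n(x)-\mathbf n(x')\big)\cdot\grad^\perp\kk(x-x')\,dx\,dx',
\]
which is controlled by \eqref{riesz}. In the second, move the singular integral onto $w_{\rm I}\mathbf n$ to obtain $\int w_{\rm II}F$. Then apply \eqref{pointwise}, together with the first bound in \eqref{twofacts} on $\{\Phi\in\cJ_2\}$ and the second bound elsewhere.

Adding \eqref{qdifference}, we conclude that $\dot X\lesssim X\log(2+1/X)$. Osgood's lemma and \eqref{coercive} prove the claim.
\end{proof}

\noindent\textbf{Claim 4:} \emph{Theorem \ref{rough} holds for general $P$.}

\begin{proof}
Mollify $P$ and subtract a constant, obtaining smooth nondecreasing functions $P^\epsilon$ with $P^\epsilon(0)=0$. For small $\epsilon$, their $C^\gamma$ norms and their derivatives outside $\cJ_0$ are uniformly bounded on the range of $\Phi_0$. By Claim 2, the corresponding solutions exist on a common interval $[0,T_0]$. The functions $\Phi^\epsilon$ are uniformly Lipschitz in $(x,t)$, and $q^\epsilon$ and $\partial_tq^\epsilon$ are bounded in every $H^k$.

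Along a subsequence, $\Phi^\epsilon\to\Phi$, $g^\epsilon\to P(\Phi)$, and $q^\epsilon\to q$ uniformly. The velocities converge in $L^2$ of the cylinder and in $L^2_{loc}(\Sigma)$. Hence the limit is a renormalized solution. The bounds of Claim 1 and Proposition \ref{propagation}(2) pass to the limit, which proves (a). Applying Claim 3 to $(q^\epsilon,g^\epsilon)$ and letting $\epsilon\to0$ proves (b). Part (c) is Claim 2.
\end{proof}

\section{Construction of Thin Smooth Fronts}

We prove Theorem \ref{thin}. We use disjoint charts of type (B), with $J=[-1,1]$, $\gamma=1$, and $n=6$. Here $g_1$ is constant, so the derivatives of $S$ are bounded. Sums are taken over the curves of the sharp front, and we drop the superscript $\delta$.

Let $S^\sharp$ be the function $S$ for the sharp front. Let $a^\sharp$ and $Q_a^\sharp$ be $a[Y]$ and $Q_a$ for $Y=0$. Then $\partial_sQ_a^\sharp=Q^\sharp_{D_sa}$. Equation \eqref{sharp} says that $H^\sharp(s,0)$ does not depend on $s$, so
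\begin{equation}\label{cancel}
Q^\sharp_{D_s^lK}+\partial_s^lS^\sharp(s,0)=0\qquad(l\ge1).
\end{equation}
For $l\ge1$, the kernel $(D_s^lK)^\sharp$ is bounded by \eqref{gain}. The functions
\[
c_l(s,t)=Q^\sharp_{D_rD_s^lK}+\partial_s^l\partial_rS^\sharp(s,0)-\int(D_s^lK)^\sharp\,ds'
\]
are smooth, depend only on the sharp front, and satisfy $\partial_sc_l=c_{l+1}$. Set
\[
\epsilon=\delta|\log\delta|,\qquad Z=\sum\|\langle y\rangle\|_{L^2(\T)}+\delta^{-1}\|q-q^\sharp\|_{H^3}.
\]

\medskip
\noindent\textbf{Claim 1:} \emph{Suppose that \eqref{bootstrap} holds in each chart on $[0,t_1]\subset[0,T]$ and that $\delta\le\delta_0(M)$. Then $Z\lesssim1$, and for $l\ge1$,}
\begin{equation}\label{expansion}
\delta^{-1}W_l=c_ly+O(\epsilon+Z),\qquad v_l=c_l+O(\epsilon).
\end{equation}

\begin{proof}
Integrating a test function over $r$ between $0$ and $\delta y$ shows that
\[
\|g-g^\sharp\|_*\lesssim\delta\sum\|\langle y\rangle\|_{L^2}+\delta^2.
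\]
The same bound holds for the part of $g-g^\sharp$ in each chart. We also have
\[
(\partial_t+u\cdot\grad)(q-q^\sharp)=-(u-u^\sharp)\cdot\grad q^\sharp.
\]
As long as $\|q-q^\sharp\|_{H^3}\le1$, Lemma \ref{elliptic} gives
\begin{equation}\label{qthin}
\tfrac d{dt}\|q-q^\sharp\|_{H^3}\lesssim\delta(Z+\delta).
\end{equation}
Hence $Z\lesssim1$, and the proviso holds for small $\delta$. The difference $S-S^\sharp$ comes only from $R$ and from the other charts. So its derivatives are $O(\delta Z+\delta^2)$.

For $0<\tau\le1$, let $Q_a^\tau$ be $Q_a$ computed for the curves $\tau Y$. The computation leading to \eqref{identity} gives
\begin{equation}\label{tau}
\partial_\tau Q_a^\tau=\delta\iint(y'-y)\,a[\tau Y]+\delta y\,Q^\tau_{D_ra}.
\end{equation}
For $a\in\cK^{-1}$ we have $\iint|a[\tau Y]|\lesssim|\log(\tau\delta)|$. Integrating \eqref{tau} gives $Q_a^\tau=Q_a^\sharp+O(\epsilon)$. If $a\in r\cK^{-1}+\cK^0$, then moreover
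\[
|a[\tau Y]-a^\sharp|\lesssim\frac{\tau\delta}{|s-s'|+\tau\delta|\alpha-\alpha'|},\qquad\text{and so}\qquad\iint|a[\tau Y]-a^\sharp|\lesssim\epsilon.
\]
These two bounds prove the expansion of $v_l$. Inserting them in \eqref{tau}, with $a=D_s^lK$, gives
\[
\delta^{-1}(Q_a-Q_a^\sharp)=\int a^\sharp\,\big(\langle y\rangle(s')-y\big)\,ds'+y\,Q^\sharp_{D_ra}+O(\epsilon).
\]
The term containing $\langle y\rangle$ is $O(Z)$. Adding the Taylor expansion of $\partial_s^lS(s,\delta y)$ and using \eqref{cancel} proves the expansion of $W_l$.
\end{proof}

\noindent\textbf{Claim 2:} \emph{Part (a) of Theorem \ref{thin} holds.}

\begin{proof}
By Claim 1, \eqref{bootstrap} implies $|W_l|\lesssim\delta$, so Proposition \ref{propagation} applies. Take $M=2C_0$. Part (1) of the proposition strictly improves \eqref{bootstrap} up to a time $T_0$ independent of $\delta$. The curves remain in $\T\times I_0$ because $|Y|\lesssim\delta$. Since $\|q\|_{H^3}\lesssim1$ and $|\grad g|\lesssim1/\delta$, the classical solution continues to $T_0$. The stated bounds follow from part (2) of the proposition and from $Z\lesssim1$.
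\end{proof}

\noindent\textbf{Claim 3:} \emph{Part (b) of Theorem \ref{thin} holds.}

\begin{proof}
Particles in the layer circulate at speed about $|\Lambda|$, and this averages out the source $c_ly$ in \eqref{expansion}. Suppose that \eqref{bootstrap} holds on $[0,t_1]\subset[0,T]$, with $M$ to be chosen. Since $\int y\,ds=\alpha$ and $\langle\alpha\rangle=0$, Poincar\'e's inequality gives
\[
y=\alpha+O_1,\qquad\|\langle y\rangle\|_{L^2}\lesssim E_1.
\]
For $1\le l\le m$, set
\[
f_l=\partial_s^ly-\frac{\alpha c_l}{\Lambda}.
\]
By Lemma \ref{kernels}(3) and $\langle\alpha\rangle=0$, we have $L_K(\alpha c_{l+1})=-\Lambda\alpha c_{l+1}+O(1)$. Also $\dot\Lambda/\Lambda=-\dot\ell/\ell$ is bounded. The term $\alpha c_{l+1}$ therefore cancels when we combine Lemma \ref{differentiated} with \eqref{expansion}, and
\[
\partial_tf_l=L_K\partial_sf_l+B_0\partial_sf_l+O_l+O\big(Z+|\Lambda|^{-1}\big).
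\]
Initially $f_l=O(|\Lambda|^{-1})$. The first estimate of Lemma \ref{linear}, summed over $l$ and over the curves and combined with \eqref{qthin}, gives $E_m+Z\lesssim|\log\delta|^{-1}$. The second estimate then gives $e\lesssim|\log\delta|^{-1}$.

By Lemma \ref{velocity} and \eqref{expansion},
\[
\|v_s-c_1\|_{H^{n+1}}\lesssim|\log\delta|^{-\vartheta}.
\]
For $\delta\le\delta_0(M)$, we conclude that $e\le1$ and $\|v_s\|_{H^{n+1}}\le1+\|c_1\|_{H^{n+1}}$. By \eqref{transport}, the left side of \eqref{bootstrap} is then at most a constant $C_*$ which depends on the sharp front and on $T$, but not on $M$. Taking $M=2C_*$ closes the continuity argument on $[0,T]$. The remaining bounds follow as in Claim 2, and $|y-\alpha|\lesssim e$.
\end{proof}

\section{Appendix}

We state the first proposition for the bottom lid. Extend $\lambda$ smoothly to $[0,\infty)$ so that it is positive and eventually constant.

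\begin{prop}[\textbf{Surface Kernel}]\label{kernelprop}
There is a function $N(x,z)$, radial in $x$, such that $\cL N=0$ for $z>0$, $-\partial_zN(\cdot,0)$ is the Dirac mass plus a Schwartz function, and $|\partial^\beta N|\lesssim(|x|+z)^{-1-|\beta|}$. The trace $\kk=N(\cdot,0)$ satisfies \eqref{kernel} with $c_0=\sqrt{\lambda(0)}/2\pi$, and $\hat\kk$ is a symbol of order $-1$.
\end{prop}

\begin{proof}
For $0\le\epsilon\le1$, let $U(\cdot\,;\epsilon)\in H^1(0,\infty)$ solve
\[
\partial_Z\big(\lambda(\epsilon Z)\partial_ZU\big)=U,\qquad-\partial_ZU(0;\epsilon)=1.
\]
This problem remains uniformly coercive after conjugation by $e^{aZ}$ for small $a>0$. Derivatives in $\epsilon$ produce only powers of $Z$, which are absorbed by decreasing $a$. Thus $U$ is smooth, and all its derivatives decay exponentially in $Z$, uniformly in $\epsilon$. Moreover $U(0;0)=\sqrt{\lambda(0)}$.

Let $\chi$ be smooth and radial, vanishing for $|\xi|\le1$ and equal to one for $|\xi|\ge2$. Define
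\[
\hat N(\xi,z)=\chi(\xi)\,|\xi|^{-1}U\big(z|\xi|;|\xi|^{-1}\big).
\]
The equation and the boundary condition hold by construction, and
\[
|\partial_\xi^\beta\partial_z^l\hat N|\lesssim|\xi|^{l-1-|\beta|}e^{-az|\xi|}.
\]
These symbol bounds imply the bounds on $N$. Finally, $\hat\kk-\sqrt{\lambda(0)}\,\chi|\xi|^{-1}$ is a symbol of order $-2$, so its kernel has at most a logarithmic singularity.
\end{proof}

The last proposition shows that Theorem \ref{thin} applies to every smooth initial front. For SQG it is Gancedo's theorem \cite{Gancedo}. We follow his argument, written in the tangent angle as in \cite{hls}.

\begin{prop}[\textbf{Sharp Fronts}]\label{sharpexists}
Suppose that $g_0$ vanishes near $\partial\Omega$ and is locally constant outside finitely many disjoint, smooth, embedded closed curves. Then there is a smooth sharp front with data $(q_0,g_0)$ on some time interval.
\end{prop}

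\begin{proof}
In \eqref{decomposition}, replace $\kk$ by a smooth radial truncation $\kk_\epsilon$ which vanishes near the origin, and keep the operator $R$. The velocity on the lids is then smooth, and iteration gives a smooth evolution of $q$ and the curves. The bounds on $q$ in \eqref{standard} are uniform in $\epsilon$. It remains to bound the curves.

Write $\Gamma_s=\ell e^{i\theta}$ and $\Gamma_t=(V_1+iV_2)e^{i\theta}$. Constant speed means that
\[
\partial_sV_1=V_2\theta_s+\dot\ell,\qquad\ell\theta_t=\partial_sV_2+V_1\theta_s,
\]
and we take $V_1$ to have mean zero. The normal velocity is
\[
V_2=\pm b\ell\int\sin(\theta'-\theta)\,\mathbf k\,ds'+U(\Gamma)\cdot ie^{i\theta},\qquad\mathbf k=\kk_\epsilon(\Gamma-\Gamma'),
\]
where the smooth field $U$ comes from $R$ and the other curves.

Fix $m\ge8$ and let $X=1+\|\theta_s\|_{H^{m-1}}$. Constants may depend on the derivatives of $\theta$ of order at most $m/2+2$, on $\ell^{\pm1}$, on the chord-arc constants, and on the distances between the curves and to $\partial\Omega$. With $s'=s+\sigma$ and $|\sigma|\le1/2$,
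\begin{gather*}
|\Gamma-\Gamma'|^2=\ell^2\sigma^2\mathcal A,\qquad\mathcal A=\int_0^1\!\!\int_0^1\cos\Delta\,da_1\,da_2\gtrsim1,\\
\Delta=\theta(s+a_1\sigma)-\theta(s+a_2\sigma).
\end{gather*}
For $1\le k\le m+1$, each term of $\cD^k\cos\Delta$ has at least two factors among $\sin\Delta$ and the derivatives of $\Delta$. All but one of them are $O(|\sigma|)$. Hence $\|\cD^k\mathcal A\|_{L^2(ds)}\lesssim|\sigma|X$ for $1\le k\le m$. For $k=m+1$, an integration by parts in $a_1$ or $a_2$ in the top term gives the bound $X$. Therefore
\[
\|\cD^k\mathbf k\|_{L^2(ds)}\lesssim X\quad(1\le k\le m),\qquad\|\cD^{m+1}\mathbf k\|_{L^2(ds)}\lesssim X/|\sigma|,
\]
and $\cD^k\mathbf k$ is bounded for $1\le k\le(m+1)/2$.

Now differentiate $V_2$ a total of $m+1$ times, and put $f=\partial_s^m\theta$. Except in the leading term, each factor $1/|\sigma|$ is compensated by $\sin(\theta'-\theta)$ or by a low derivative of $\theta'-\theta$. Thus, up to an error $O(X)$ in $L^2$,
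\[
\partial_s^{m+1}V_2=\pm b\ell\int(f_s'-f_s)\cos(\theta'-\theta)\,\mathbf k\,ds'-\big(U(\Gamma)\cdot e^{i\theta}\big)f_s.
\]
The same bounds give $\|V_2\|_{C^1}\lesssim1$ and $\|V_2\|_{H^{m-1}}+\|V_1\|_{H^m}\lesssim X$. The kernel $\cos(\theta'-\theta)\mathbf k$ is symmetric and its $\cD$-derivative is bounded. The symmetrization in Lemma \ref{linear} then yields $\dot X\lesssim X$.

Since $\Gamma_t$ and $\partial_s\Gamma_t$ are bounded, the geometric constants persist for a short time. The estimate thus closes for $m=8$, on an interval independent of $\epsilon$. For larger $m$ it is linear, given the bound for $m-1$. By compactness we pass to the limit in the equation for $q$ and in \eqref{sharp}. Differentiating the equations gives smoothness in time.
\end{proof}

\end{document}
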